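\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\bRic}{\overline{\mathrm{Ric}}}
\newcommand{\bSec}{\overline{\mathrm{Sec}}}
\newcommand{\Scal}{\mathrm{Scal}}
\newcommand{\lip}{\mathrm{Lip}}
\newcommand{\di}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{\textbf{Harmonic spinors, splitting theorems and the stable Bernstein problem in K\"ahler and Ricci-flat manifolds}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study complete, two-sided, immersed stable minimal hypersurfaces in K\"ahler manifolds with non-negative Ricci curvature and in manifolds with a parallel spinor. No assumption is made on sectional curvature, properness or volume growth. We prove the Stable Bernstein Theorem in every closed manifold of dimension at most $7$ with a parallel spinor; this dimension is optimal. In dimension up to $16$, closed K\"ahler manifolds with positive Ricci curvature and closed simply connected manifolds with a parallel spinor contain no such hypersurface, and the diameter of a complete two-sided minimal hypersurface is bounded linearly by its Morse index. We also prove a splitting theorem, valid in every dimension when the ambient space is closed.
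\end{abstract}

\noindent\textbf{MSC2020}: 53C42, 53C27, 53C24, 53C25.

\noindent\textbf{Keywords:} Stable minimal hypersurfaces, splitting, parallel spinors, special holonomy, Dirac operator.

\section{Introduction}

Let $M^n\to(N^{n+1},\bar g)$, $n\ge2$, be a two-sided minimal immersion with unit normal $\nu$ and shape operator $A$. Manifolds are connected and without boundary. An open set $U\subset M$ is \emph{stable} if
\begin{equation}\label{stab}
\int q\phi^2\le\int|\nabla\phi|^2\quad\forall\,\phi\in\lip_c(U),\qquad\text{where } q\doteq|A|^2+\bRic(\nu,\nu).
\end{equation}
If $\bRic\ge0$ and $M$ is closed and stable, then $q\equiv0$, as observed by Simons \cite{simons}. The Stable Bernstein Problem in $N$ asks whether a \emph{complete} stable $M$ must be totally geodesic. For $n=2$, the condition $\bRic\ge0$ suffices \cite{fcs,sy}.

In higher dimensions, the difficulty is visible in the Gauss equation
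\begin{equation}\label{gauss}
\Ric(X,X)=\bRic(X,X)-\bar g(\bar R(X,\nu)\nu,X)-|AX|^2 .
\end{equation}
The middle term is not controlled by $\bRic$. Thus $M$ need not satisfy a spectral Ricci lower bound, which is the starting point of the structure theory of Catino, Mari, Mastrolia \& Roncoroni \cite{cmmr}. The obstruction is real: Chodosh, Li \& Stryker \cite[Section 1.2]{cls} constructed a complete stable $M^3\to N^4$ with infinitely many ends and with $\bRic\ge\bar g$ on a neighbourhood of its image.

We show that the obstruction disappears under the following condition:
\begin{equation}\label{P}\tag{P}
\bRic\ge0,\ \text{ and $N$ has a spin$^c$ structure with a non-zero parallel spinor.}
\end{equation}
Here the connection on the determinant line bundle is arbitrary. Condition \eqref{P} holds for every K\"ahler manifold with $\bRic\ge0$, for every spin manifold with a parallel spinor, and for products of these, see \cite{moroianu}. Outside of \eqref{P}, ``parallel spinor'' refers to the spin case. Such manifolds are Ricci-flat, and they include Calabi--Yau, hyperk\"ahler, $G_2$ and $\mathrm{Spin}(7)$ manifolds.

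\begin{theorem}\label{teo_bernstein}
Let $N$ be a closed manifold of dimension at most $7$ whose universal covering has a non-zero parallel spinor. Then every complete, two-sided stable minimal hypersurface $M\to N$ is totally geodesic.
\end{theorem}

\begin{remark}
The dimension is optimal, since the non-flat minimizers in $\R^8$ of \cite{hs} project to a flat $8$-torus. For flat $N$, the statement is the Euclidean Stable Bernstein Theorem. We use that theorem, and the curvature estimates it implies, in the proof of Theorem \ref{teo_bernstein}. The other results of this paper do not depend on it.
\end{remark}

In the absence of a flat factor, much more is true, well beyond dimension $7$. Balls $B_R(o)$ are always intrinsic.

\begin{theorem}\label{teo_index}
Let $N$ be a closed manifold of real dimension at most $16$. Assume that either
\begin{itemize}
\item[(i)] $N$ is K\"ahler and $\bRic\ge\kappa\bar g$ for some $\kappa>0$, or
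\item[(ii)] $\pi_1(N)$ is finite and the universal covering has a non-zero parallel spinor.
\end{itemize}
Then there is $R_0=R_0(N)$ such that every stable ball $B_R(o)\Subset M$ of a two-sided minimal hypersurface $M\to N$ has $R\le R_0$. Consequently, a complete two-sided minimal hypersurface is never stable, and
\[
\operatorname{diam}M\le 2R_0\operatorname{Ind}(M).
\]
In particular, it is compact if its Morse index is finite. In case (i), $R_0=C/\sqrt\kappa$ for an absolute constant $C$.
\end{theorem}

Our third result is a splitting theorem. It does not require $N$ to be complete.

\begin{theorem}\label{teo_split}
Let $M^n\to N^{n+1}$ be a complete, non-compact, two-sided stable minimal hypersurface in a manifold satisfying \eqref{P}. Assume that $n\le15$, or that all ends of $M$ have infinite volume. Then one of the following holds:
\begin{itemize}
\item[(i)] $M$ is non-parabolic, has only one end, carries no non-zero $L^2$ harmonic $1$-form, and $H^1_c(M)=0$;
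\item[(ii)] $M$ is totally geodesic, $\bRic(\nu,\nu)\equiv0$ and $\Ric\ge0$.
\end{itemize}
In particular, if $M$ has more than one end, then it is totally geodesic and isometric to $\R\times\Sigma$ with $\Sigma$ compact.
\end{theorem}

If $N$ is closed, or has bounded geometry, all ends of $M$ have infinite volume \cite{frensel}. In that case Theorem \ref{teo_split} holds in every dimension.

\subsection*{Related results}

The closest earlier results for $n\ge3$ are the following.
\begin{itemize}
\item The Euclidean Stable Bernstein Theorem is due to Chodosh \& Li \cite{cl} in $\R^4$, to Chodosh, Li, Minter \& Stryker \cite{clms} in $\R^5$, to Mazet \cite{mazet} in $\R^6$, and to Hong, Li \& Wang \cite{hlw} in $\R^7$.
\item Shen \& Ye \cite{shenye}, and Catino, Mastrolia \& Roncoroni \cite{cmr}: closed manifolds with $\bSec>0$ of dimension at most $6$ contain no complete two-sided stable minimal hypersurface.
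\item Chodosh, Li \& Stryker \cite{cls}, and Hong \& Wang \cite{hw4,hw5}: such hypersurfaces are totally geodesic in complete manifolds of dimension $4$ or $5$ with $\bSec\ge0$ and uniformly positive scalar curvature.
\item Li \& Wang \cite{liwang}, extending Cao, Shen \& Zhu \cite{csz}: if $N$ is complete with $\bSec\ge0$ and $M$ is proper and stable, then $M$ has one end or splits. In \cite[Theorems 1.3 and 1.5]{cmmr}, properness is removed for $n\le5$, and non-negative bi-Ricci curvature is shown to suffice for $n\le4$.
\item Bei \& Pipoli \cite{beipipoli} combined stability with the Lichnerowicz formula to prove vanishing theorems for $L^2$ harmonic spinors. Spinorial proofs of the Euclidean theorem in $\R^3$ and $\R^4$ appear in \cite{stryker,spinor4}.
\end{itemize}
A Ricci-flat metric with non-negative sectional or bi-Ricci curvature is flat. Hence the above rigidity and splitting theorems do not apply, for example, to a Ricci-flat K3 surface.

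\subsection*{The eigenvalue estimate and the method}

The parallel spinor restricts to a harmonic spinor $\psi$ of unit length on $M$, and the Dirac operator satisfies
\[
D^2\ge\nabla^*\nabla-\tfrac14q .
\]
This replaces the missing bound $\Ric\ge-\beta q g$. The splitting theorem in \cite{cmmr} holds for general potentials when $\beta<\frac4{n-1}$, and $\bSec\ge0$ gives $\beta=\frac{n-1}n$. The much smaller coefficient $\frac14$ explains our range of dimensions. The main analytic result is a bound of Cheng's type for the first Dirichlet eigenvalue of the Laplacian.

\begin{theorem}\label{teo_eigen}
There is an absolute constant $C$ with the following property. If $M^n\to N^{n+1}$ is a two-sided minimal hypersurface, $n\le15$ and $N$ satisfies \eqref{P}, then every stable ball $B_R(o)\Subset M$ satisfies
\[
\lambda_1(B_R(o))\le CR^{-2}.
\]
\end{theorem}

Upper bounds for $\lambda_1$ through the refined Kato inequality for spinors were obtained by Davaux \cite{davaux} and by Wang \& Zhu \cite{wangzhu}, who use index theory to put zero in the spectrum of $D$. No such index is available in Theorem \ref{teo_eigen}. We prove instead that a spectral gap makes $D$ invertible with respect to every almost superharmonic weight. For a suitable weight, this contradicts the existence of $\psi$.

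\begin{remark}
The bound $n\le15$ comes from the constants in Proposition \ref{prop_weight}, and we do not know whether it is sharp. Our arguments do not settle the Stable Bernstein Problem in general closed manifolds with $\bSec\ge0$.
\end{remark}

Section \ref{sec_spin} contains the spinorial identities. Theorems \ref{teo_eigen} and \ref{teo_split} are proved in Section \ref{sec_est}, and Theorems \ref{teo_index} and \ref{teo_bernstein} in Section \ref{sec_app}.

\section{Spinors along a minimal hypersurface}\label{sec_spin}

In this section and the next, $N$ satisfies \eqref{P} and $M\to N$ is two-sided and minimal. We use the convention $X\cdot X\cdot=-|X|^2$, and $\langle\,,\rangle$ denotes the real part of the Hermitian product.

Let $\Psi$ be a parallel spinor with $|\Psi|=1$, and let $i\Theta$ be the curvature of the determinant line bundle. The spinorial curvature annihilates $\Psi$. This fact and its contraction read (see \cite[Section 3.1]{friedrich} or \cite{moroianu})
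\begin{gather}
\frac14\sum_{a,b}\bar g(\bar R(X,Y)e_a,e_b)\,e_a\cdot e_b\cdot\Psi+\frac i2\Theta(X,Y)\Psi=0,\label{curv}\\
\bRic(X)\cdot\Psi=i\,(X\lrcorner\,\Theta)\cdot\Psi .\label{ricci}
\end{gather}

Let $\mathbb S$ be the pull-back to $M$ of the spinor bundle of $N$. With $A=-\bar\nabla\nu$, set
\[
c(X)=X\cdot\nu\cdot,\qquad \nabla_X=\bar\nabla_X-\tfrac12c(AX),\qquad D=\sum_{j=1}^n c(e_j)\nabla_{e_j}.
\]
By the spinorial Gauss formula \cite{baer,nakad}, $\mathbb S$ consists of one or two copies of the spinor bundle of the induced spin$^c$ structure, with its connection. Therefore $D$ is formally self-adjoint and
\begin{equation}\label{lich}
D^2=\nabla^*\nabla+\mathscr R,\qquad\mathscr R=\tfrac14\Scal+\tfrac i2c(\Theta|_M).
\end{equation}

\begin{lemma}\label{lem_spin}
Let $\psi=\Psi|_M$. Then:
\begin{itemize}
\item[(a)] $|\psi|=1$, $\nabla_X\psi=-\frac12c(AX)\psi$ and $D\psi=0$;
\item[(b)] $\mathscr R\ge-\frac14q$;
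\item[(c)] if $q\equiv0$, then $\Ric=\bRic|_M$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) follows from the definitions and from $\sum_jc(e_j)c(Ae_j)=-\operatorname{tr}A=0$.

To prove (b), write at a given point $\Theta=\sum_jr_j\,u_j\wedge v_j$, with $r_j>0$ and $\{u_j,v_j\}$ orthonormal. By \eqref{ricci}, $|\bRic(X)|=|X\lrcorner\,\Theta|$ for all $X$. A non-negative square root is unique, so
\[
\bRic=\sum_jr_j(u_j\otimes u_j+v_j\otimes v_j).
\]
The restriction of $u_j\wedge v_j$ to $TM$ is decomposable. Its norm $s_j$ satisfies $s_j^2=1-u_j(\nu)^2-v_j(\nu)^2$. Hence $c(\Theta|_M)$ has operator norm at most $\sum_j r_js_j$, while
\[
\bRic(\nu,\nu)=\sum_jr_j(1-s_j^2),\qquad\Scal=2\sum_jr_js_j^2-|A|^2
\]
by the Gauss equation. It follows that
\[
4\mathscr R+q\ge\sum_jr_j\big(2s_j^2-2s_j+1-s_j^2\big)=\sum_jr_j(1-s_j)^2\ge0.
\]

For (c), take $X$ tangent to $M$ and $Y=\nu$ in \eqref{curv}. Since $\bRic(\nu,\nu)=0$, we have $\nu\lrcorner\,\Theta=0$. Since $A=0$, the terms with both $e_a$ and $e_b$ tangent vanish by the Codazzi equation. What remains is $(\bar R(X,\nu)\nu)\cdot\nu\cdot\Psi=0$. Thus $\bar R(X,\nu)\nu=0$, and \eqref{gauss} concludes the proof.
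\end{proof}

If $M$ is stable, then \eqref{lich}, (b) and Kato's inequality give
\begin{equation}\label{coercive}
\int|\nabla\chi|^2\le\frac43\int|D\chi|^2\qquad\forall\,\chi\in C_c^\infty(\mathbb S).
\end{equation}
If moreover $q\not\equiv0$, then $-\Delta$ is subcritical by \eqref{stab}. By the ground state alternative (see \cite[Theorem 2.3]{cmmr}), $M$ is then non-parabolic, and for each compact $Z\subset M$
\begin{equation}\label{hardy}
\int_Z\phi^2\le C_Z\int|\nabla\phi|^2\qquad\forall\,\phi\in\lip_c(M).
\end{equation}
On a complete $M$, we denote by $\eta_R$ a smooth cut-off with values in $[0,1]$, equal to $1$ on $B_R(o)$, supported in $B_{2R}(o)$ and satisfying $|\nabla\eta_R|\le2/R$.

\section{Weighted estimates, eigenvalue bounds and splitting}\label{sec_est}

For a real function $h$, write $D_h\doteq D+ih$. The potential $h$ will serve to localize the Dirac equation, as Callias potentials do in \cite{cz}.

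\begin{proposition}\label{prop_weight}
Let $n\le15$, let $U\subset M$ be stable and let $1\le p\le\frac{1001}{1000}$. Let $h\ge0$ be locally Lipschitz on $U$ with $|\nabla h|\le h^2/5$. Let $0<\Gamma\in C^2(U)$ satisfy $\Delta\Gamma\le\tau\Gamma$ for a constant $\tau\ge0$. Then, for each $\chi\in C_c^\infty(U,\mathbb S)$, the function $\phi=\Gamma^{-p/2}|\chi|$ satisfies
\begin{equation}\label{weight}
\int|\nabla\phi|^2\le C_0\int\Gamma^{-p}|D_h\chi|^2+C_0\tau\int\phi^2,
\end{equation}
where $C_0\ge1$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $w=|\chi|$ and $\theta=2/31$. At a point where $w$ is differentiable, choose a frame with $\nabla w$ proportional to $e_1$, and put $y^2=\sum_{j\ge2}|\nabla_j\chi|^2$. Then
\[
|\nabla w|\le|\nabla_1\chi|\le\sqrt{14}\,y+hw+|D_h\chi|.
\]
Since $14+\frac54+\frac14=\frac1\theta$, the Cauchy--Schwarz inequality gives $\theta|\nabla w|^2\le y^2+\frac45h^2w^2+4|D_h\chi|^2$. Therefore
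\begin{equation}\label{kato}
|\nabla\chi|^2\ge(1+\theta)|\nabla w|^2-\tfrac45h^2w^2-4|D_h\chi|^2 .
\end{equation}
Set $b=\nabla\log\Gamma$ and
\begin{gather*}
\mathcal E=\int|\nabla\phi|^2,\qquad\mathcal B=\int\phi^2|b|^2,\qquad\mathcal J=\int\phi\, g(b,\nabla\phi),\\
\mathcal I=\int\Gamma^{-p}|D_h\chi|^2,\qquad\mathcal T=\tau\int\phi^2 .
\end{gather*}
We pair the identity
\[
D_h^*D_h\chi=\nabla^*\nabla\chi+\big(\mathscr R+h^2+ic(\nabla h)\big)\chi
\]
with $\Gamma^{-p}\chi$ and integrate by parts. The left-hand side is at most $\mathcal I+p\sqrt{\mathcal I\mathcal B}$. On the right we use Lemma \ref{lem_spin}(b), inequality \eqref{kato} and $h^2-|\nabla h|\ge\frac45h^2$. This yields
\[
5\mathcal I+p\sqrt{\mathcal I\mathcal B}\ge\int\Gamma^{-p}\Big[(1+\theta)|\nabla w|^2-p\,w\,g(b,\nabla w)\Big]-\frac14\int q\phi^2 .
\]
Substituting $\Gamma^{-p/2}\nabla w=\nabla\phi+\frac p2\phi b$ and using \eqref{stab}, we obtain
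\begin{equation}\label{mid}
5\mathcal I+p\sqrt{\mathcal I\mathcal B}\ge\Big(\frac34+\theta\Big)\mathcal E+\theta p\,\mathcal J-\frac{(1-\theta)p^2}4\mathcal B .
\end{equation}
Testing $\Delta\Gamma\le\tau\Gamma$ with $\phi^2/\Gamma$ gives $2\mathcal J\ge\mathcal B-\mathcal T$. As $2\mathcal J\le\frac12\mathcal B+2\mathcal E$, it also gives $\mathcal B\le4\mathcal E+2\mathcal T$. Insert the first inequality in \eqref{mid}. The resulting coefficient of $\mathcal B$ lies in $(-\frac14,0)$, so we can insert the second and get
\[
5\mathcal I+p\sqrt{\mathcal I(4\mathcal E+2\mathcal T)}\ge\gamma(p)\,\mathcal E-\mathcal T,\qquad\gamma(p)\doteq\frac34+\theta+2\theta p-(1-\theta)p^2 .
\]
We have $\gamma(1)=4\theta-\frac14=\frac1{124}$, and $|\gamma'|<2$ in our range of $p$. Thus $\gamma(p)>\frac1{200}$, and Young's inequality gives \eqref{weight}.
\end{proof}

In the next proof the weight comes from a resolvent of the Laplacian. Weights of this kind were used by Nelli \& Pontuale \cite{np} for hypersurfaces of constant mean curvature in Euclidean space.

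\begin{proof}[Proof of Theorem \ref{teo_eigen}]
Write $B_\rho=B_\rho(o)$ and $r=\operatorname{dist}(o,\cdot)$. The number
\[
\Lambda=\sup_{0<\rho\le R}\rho^2\lambda_1(B_\rho)
\]
is positive and finite, because $\lambda_1(B_\rho)$ is non-increasing and has the Euclidean asymptotics as $\rho\to0$. Fix $\rho\le R$ such that $\lambda\doteq\lambda_1(B_\rho)$ satisfies $\rho^2\lambda\ge\Lambda/2$. Then $\lambda_1(B_{\rho/4})\le32\lambda$. It suffices to bound $\rho^2\lambda$.

\smallskip
\noindent\textbf{Step 1: the weight.}
Take a smooth domain $\Omega'$ with $B_{\rho/4}\subset\Omega'\Subset B_{\rho/3}$. Let $\varphi\ge0$ be its first Dirichlet eigenfunction, extended by zero; its eigenvalue satisfies $\lambda'\le32\lambda$. Let $\Omega\Subset M$ be a smooth domain containing $\overline{B_\rho}$. Put $\tau=\lambda/(2C_0)$ and solve
\[
\tau\Gamma-\Delta\Gamma=\varphi\ \text{ on }\Omega,\qquad\Gamma=0\ \text{ on }\partial\Omega .
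\]
Then $\Gamma\in C^2(\Omega)$ is positive and $\Delta\Gamma\le\tau\Gamma$. The divergence theorem gives $\tau\int_\Omega\Gamma\le\int\varphi$. Comparison on $\Omega'$ gives $\Gamma\ge\varphi/(\tau+\lambda')\ge\varphi/(33\lambda)$. Hence
\begin{equation}\label{mass}
\int_\Omega\Gamma\le66\,C_0\int_{B_{\rho/3}}\Gamma .
\end{equation}
Apply Proposition \ref{prop_weight} on $B_\rho$ with $p=1$ and $h=5/(\rho-r)$. Since $\lambda\int\phi^2\le\int|\nabla\phi|^2$ and $C_0\tau=\lambda/2$,
\begin{equation}\label{gap}
\lambda\int\Gamma^{-1}|\chi|^2\le2C_0\int\Gamma^{-1}|D_h\chi|^2\qquad\forall\,\chi\in C_c^\infty(B_\rho,\mathbb S).
\end{equation}

\smallskip
\noindent\textbf{Step 2: $D_h(C_c^\infty(B_\rho,\mathbb S))$ is dense in $L^2(B_\rho,\mathbb S)$.}
If $\sigma\in L^2$ is orthogonal to this space, then $D\sigma=ih\sigma$ weakly, so $\sigma\in H^1_{\mathrm{loc}}$. Pairing with $i\eta\sigma$, for $0\le\eta\in\lip_c(B_\rho)$, and integrating by parts gives
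\[
2\int h\eta|\sigma|^2=\int\langle\sigma,ic(\nabla\eta)\sigma\rangle\le\int|\nabla\eta||\sigma|^2 .
\]
Take $\eta=(\rho-r-\eps)_+$ and let $\eps\to0$. We get $10\int|\sigma|^2\le\int|\sigma|^2$, so $\sigma=0$.

\smallskip
\noindent\textbf{Step 3: testing against $\psi$.}
Let $0\le F\le1$ be Lipschitz, with $F=1$ on $B_{\rho/3}$, $F=0$ outside $B_{\rho/2}$ and $|\nabla F|\le6/\rho$. Since $D\psi=0$ and $|\psi|=1$,
\[
|D_h^*(F\psi)|\le|\nabla F|+hF\le16/\rho .
\]
By Step 2 there are $\chi_j\in C_c^\infty(B_\rho,\mathbb S)$ with $D_h\chi_j\to\Gamma F\psi$ in $L^2$. On $B_\rho$, the function $\Gamma$ lies between two positive constants. Thus \eqref{gap} gives
\[
\int\Gamma F^2=\lim_j\int\langle\chi_j,D_h^*(F\psi)\rangle
\le\frac{16}\rho\Big(\int_\Omega\Gamma\Big)^{\frac12}\Big(\frac{2C_0}\lambda\int\Gamma F^2\Big)^{\frac12}.
\]
Together with \eqref{mass}, this yields $\rho^2\lambda\le512\cdot66\,C_0^2$.
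\end{proof}

We turn to the splitting theorem. The next inequality replaces the Bochner formula, which is of no direct use here because of \eqref{gauss}. It holds in every dimension.

\begin{proposition}\label{prop_gaffney}
If $M$ is stable, every smooth compactly supported $1$-form $\omega$ satisfies
\[
\int|\nabla|\omega||^2\le C_n\int\big(|\di\omega|^2+|\delta\omega|^2\big).
\]
\end{proposition}

\begin{proof}
Let $V$ be the vector field dual to $\omega$, and let $\chi=c(V)\psi$. Then $|\chi|=|V|$ and $\langle\chi,\psi\rangle=0$. By Lemma \ref{lem_spin}(a),
\[
\nabla_X\chi=c(\nabla_XV)\psi-\tfrac12c(V)c(AX)\psi,\qquad\langle\nabla_X\chi,\psi\rangle=\tfrac12g(AV,X).
\]
Where $V\ne0$, project $\nabla_X\chi$ onto the orthonormal pair $\chi/|\chi|$, $\psi$. This gives, almost everywhere,
\begin{equation}\label{g1}
|\nabla\chi|^2\ge|\nabla|V||^2+\tfrac14|AV|^2 .
\end{equation}
The Clifford relations and $\operatorname{tr}A=0$ give $D\chi=c(\di\omega)\psi+(\delta\omega)\psi+c(AV)\psi$. Hence
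\begin{equation}\label{g2}
|D\chi|^2\le\Big(1+\frac1{2n}\Big)|AV|^2+C_n\big(|\di\omega|^2+|\delta\omega|^2\big).
\end{equation}
Since $A$ is traceless, $|AV|^2\le\frac{n-1}nq|V|^2$. Insert \eqref{g1} and \eqref{g2} in $\int|\nabla\chi|^2\le\int(|D\chi|^2+\frac14q|\chi|^2)$, and note that $(\frac34+\frac1{2n})\frac{n-1}n+\frac14\le1-\frac1{4n}$. We obtain
\[
\int|\nabla|V||^2\le\Big(1-\frac1{4n}\Big)\int q|V|^2+C_n\int\big(|\di\omega|^2+|\delta\omega|^2\big).
\]
By \eqref{stab}, the first term on the right can be absorbed.
\end{proof}

Ends of finite volume are excluded by using an exponent $p>1$ in Proposition \ref{prop_weight}.

\begin{proposition}\label{prop_cusp}
If $M$ is complete and stable, $n\le15$ and $q\not\equiv0$, then every end of $M$ has infinite volume.
\end{proposition}

\begin{proof}
Suppose that $E$ is an unbounded component of the complement of a compact set and that $|E|<\infty$. Let $0\le F\le1$ be smooth, zero outside $E$, and equal to $1$ on $E$ outside a compact set. Fix $p=\frac{1001}{1000}$.

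\smallskip
\noindent\textbf{Step 1: there is a harmonic function $\Gamma\ge1$ on $M$ with $\int_E\Gamma^p=\infty$.}
The construction is in the spirit of Li \& Tam \cite{litam}. Let $G$ be the minimal Green kernel. Away from its pole, it is bounded and has finite energy. Let $y_j\to\infty$ in $E$. As $G(o,y_j)$ is bounded, Harnack's inequality shows that a subsequence of $1+G(\cdot,y_j)$ converges locally smoothly to a harmonic function $\Gamma\ge1$.

For large $j$, test the equation of $G(\cdot,y_j)$ with $F\eta_R$ and let $R\to\infty$. Since $|E|<\infty$, we find $\int g(\nabla G(\cdot,y_j),\nabla F)=1$. Hence $\int g(\nabla\Gamma,\nabla F)=1$. As $\Gamma$ is harmonic, $\int Fg(\nabla\Gamma,\nabla\eta_R)=-1$ for all large $R$. Therefore $|\nabla\Gamma|\notin L^1(E)$.

Testing $\Delta\Gamma=0$ with $\Gamma^{1-p}(F\eta_R)^2$ gives
\[
(p-1)^2\int(F\eta_R)^2\Gamma^{-p}|\nabla\Gamma|^2\le4\int\Gamma^{2-p}|\nabla(F\eta_R)|^2 .
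\]
If $\int_E\Gamma^p$ were finite, the right-hand side would stay bounded as $R\to\infty$, because $\Gamma^{2-p}\le\Gamma^p$. Cauchy--Schwarz would then give $|\nabla\Gamma|\in L^1(E)$, a contradiction.

\smallskip
\noindent\textbf{Step 2: a small spinor with unit source in $E$.}
Let $\eps>0$. Set $\mu=\zeta\Gamma^p/\int\zeta\Gamma^p$, where $0\le\zeta\le1$ is smooth with compact support in $\{F=1\}$. By Step 1 we can choose $\zeta$ so that
\[
\int\mu=1,\qquad\int\Gamma^{-p}\mu^2\le\eps .
\]
Applying \eqref{coercive} and \eqref{hardy} to $\eta_R\sigma$ shows that every $L^2$ solution of $D\sigma=0$ vanishes. Hence there are $\chi_j\in C_c^\infty(\mathbb S)$ with $D\chi_j\to\mu\psi$ in $L^2$. By the same two inequalities, $\chi_j$ converges in $H^1_{\mathrm{loc}}$ to a solution of $D\chi=\mu\psi$, which is smooth and has $\nabla\chi\in L^2$. Let $w=|\chi|$.

Apply Proposition \ref{prop_weight} to $\chi_j$ with $h=0$ and $\tau=0$, and then \eqref{hardy} on $\operatorname{supp}\nabla F$. Since $\Gamma\ge1$, we can pass to the limit and get
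\begin{equation}\label{small}
\int w|\nabla F|\le C\sqrt\eps,
\end{equation}
with $C$ independent of $\eps$.

\smallskip
\noindent\textbf{Step 3: no flux escapes through $E$.}
For $\Phi\in\lip_c(M)$, the equation $D\psi=0$ gives
\[
\int\mu\Phi=\int\langle\chi,c(\nabla\Phi)\psi\rangle\le\int w|\nabla\Phi| .
\]
Take $\Phi=F\eta_R\min\{1,(2-w/s)_+\}$. For large $R$ and $s$ we obtain
\[
1\le\int w|\nabla F|+\frac{4s}R|E|+2\int_{E\cap\{w>s\}}|\nabla w| .
\]
Here $|\nabla w|\in L^1(E)$, because $|E|<\infty$. Letting $R\to\infty$ and then $s\to\infty$, we contradict \eqref{small} for small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_split}]
If $q\equiv0$, then (ii) holds by Lemma \ref{lem_spin}(c). If in addition $M$ has more than one end, it splits by Cheeger \& Gromoll's theorem \cite{cg}.

Assume $q\not\equiv0$. Then $M$ is non-parabolic. All its ends have infinite volume, by hypothesis or by Proposition \ref{prop_cusp}. An $L^2$ harmonic $1$-form $\omega$ is closed and coclosed. Proposition \ref{prop_gaffney} and \eqref{hardy}, applied to $\eta_R\omega$, show that $\omega=0$.

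To pass to $H^1_c(M)$ we use a duality argument; compare Carron \cite{carron}. Let $\alpha$ be a closed, compactly supported $1$-form. By Proposition \ref{prop_gaffney} and \eqref{hardy},
\[
\Big|\int f\,\delta\alpha\Big|=\Big|\int g(\di f,\alpha)\Big|\le C\|\Delta f\|_{L^2}\qquad\forall\,f\in C_c^\infty(M).
\]
By the Riesz theorem there is $u\in L^2(M)$ with $\delta\di u=\delta\alpha$. It is smooth, and testing with $\eta_R^2u$ gives $\di u\in L^2$. Thus $\alpha-\di u$ is an $L^2$ harmonic form, so $\alpha=\di u$.

On each end determined by a smooth compact domain containing $\operatorname{supp}\alpha$, the function $u$ is constant. As $u\in L^2$ and the end has infinite volume, the constant is zero. Hence $u$ has compact support, and $H^1_c(M)=0$. Finally, if $M$ had two ends, the differential of a function equal at infinity to $1$ on one end and to $0$ on the others would be non-zero in $H^1_c(M)$.
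\end{proof}

\section{Applications to closed ambient manifolds}\label{sec_app}

In the next two lemmas, $K$ is a closed simply connected manifold with a non-zero parallel spinor.

\begin{lemma}\label{lem_tg}
Every totally geodesic hypersurface of $\R^k\times K$ lies in $\Pi\times K$ for an affine hyperplane $\Pi\subset\R^k$. In particular, $K$ has no totally geodesic hypersurface, even locally.
\end{lemma}

\begin{proof}
The ambient metric is Ricci-flat, hence real analytic. The hypersurface is locally the exponential image of a hyperplane, so it is analytic too. In Fermi coordinates, $\bar g=\di t^2+g_t$ is analytic and
\[
g_t''=2\Ric(g_t)+g_t'g_t^{-1}g_t'-\tfrac12(\operatorname{tr}_{g_t}g_t')\,g_t' .
\]
We have $g_0'=0$, and $\Ric(g_0)=0$ by Lemma \ref{lem_spin}(c). By induction, all the $t$-derivatives of $g_t$ vanish at $t=0$. Thus $g_t=g_0$ and $\partial_t$ is parallel.

On a simply connected analytic manifold, local and global holonomy agree \cite[Chapter II, Section 10]{kn}. So $\partial_t$ extends to a global parallel vector field. Its component along $K$ vanishes because $b_1(K)=0$.
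\end{proof}

\begin{lemma}\label{lem_gap}
There is $c_K>0$ such that every two-sided hypersurface $M\to K$ satisfies
\[
c_K\int\phi^2\le\int\big(|\nabla\phi|^2+|A|^2\phi^2\big)\qquad\forall\,\phi\in C_c^\infty(M).
\]
\end{lemma}

\begin{proof}
Otherwise there are $M_j$ and $\phi_j$ with $\int\phi_j^2=1$ and $\int(|\nabla\phi_j|^2+|A|^2\phi_j^2)\to0$. On the orthonormal frame bundle of $M_j$, consider the probability measure given by $\phi_j^2$ times the Liouville measure, with fibres of unit mass. Push it forward by
\[
(e_1,\dots,e_n)\mapsto(\nu,e_1,\dots,e_n)
\]
to a measure $m_j$ on the compact frame bundle $\mathcal O$ of $K$. Along a subsequence, $m_j$ converges weakly to a probability measure $m$.

For $a\in\R^n$, let $X_a$ be the horizontal field on $\mathcal O$ which at $(e_0,\dots,e_n)$ projects to $\sum_{i\ge1}a_ie_i$. The corresponding field on the frame bundle of $M_j$ preserves the Liouville measure. Its image differs from $X_a$ by a vector of length at most $C|a||A|$. Thus, for $f\in C^\infty(\mathcal O)$,
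\[
\Big|\int X_af\,\di m_j\Big|\le C_{a,f}\int\big(|A|\phi_j^2+|\phi_j||\nabla\phi_j|\big)\to0 .
\]
So $m$, and hence its support, is invariant under the flow of each $X_a$.

The tensor $T_{abc}=\bar g(\bar R(e_a,e_b)e_c,\nu)$ on $M_j$ satisfies $|T|\le C$ and $|\nabla T|\le C(1+|A|)$. By the Codazzi equation, $T_{abc}=\pm(\nabla_aA_{bc}-\nabla_bA_{ac})$. Integrating by parts,
\[
\int\phi_j^2|T|^2\le C\int|A|\big((1+|A|)\phi_j^2+|\phi_j||\nabla\phi_j|\big)\to0 .
\]
Therefore, at each frame in $\operatorname{supp}m$, the hyperplane $e_0^\perp$ is invariant under the curvature tensor.

Fix such a frame and let $H=e_0^\perp$. By flow invariance, the parallel translate of $H$ along any geodesic with initial velocity in $H$ is again curvature invariant. By Cartan's criterion (see \cite{bco}), this implies that $H$ is tangent to a totally geodesic hypersurface. This contradicts Lemma \ref{lem_tg}.
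\end{proof}

Below we use that stability is equivalent to the existence of a positive supersolution of the Jacobi equation \cite{fcs}, and therefore lifts to coverings.

\begin{proof}[Proof of Theorem \ref{teo_index}]
Let $B_R(o)\Subset M$ be stable. In case (i), \eqref{stab} gives $\lambda_1(B_R(o))\ge\kappa$. In case (ii), a finite covering of $M$ immerses in the universal covering $K$ of $N$. The ball of radius $R$ about a lift of $o$ is relatively compact and stable. By Lemma \ref{lem_gap} and \eqref{stab}, its first eigenvalue is at least $c_K/2$. In both cases Theorem \ref{teo_eigen} gives $R\le R_0$.

Let now $M$ be complete and $R>R_0$. Every ball of radius $R$ is unstable, so $I=\operatorname{Ind}(M)\ge1$. Suppose that $I<\infty$ and $\operatorname{diam}M>2RI$. Then a minimizing segment contains the centres of $I+1$ disjoint balls of radius $R$. These give $I+1$ destabilizing functions with disjoint supports, a contradiction.
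\end{proof}

The case of $\R^3\times\mathrm{K3}$ in Theorem \ref{teo_bernstein} needs an index argument. The next lemma is a variant of the Gromov \& Lawson obstruction \cite{gl}, localized by a potential as in \cite{cz}. Twisted Dirac operators were applied to the Euclidean problem in \cite{stryker,spinor4}.

\begin{lemma}\label{lem_twist}
Let $M^6$ be a complete, non-parabolic spin manifold with $\Scal=-q$, where $q\ge0$ satisfies \eqref{stab}. Let $L$ be a Hermitian line bundle with connection, with a parallel unit section outside a compact set, and let $\omega$ be its Chern form. There is an absolute constant $C_1$ such that, if
\[
4C_1\int|\omega|\phi^2\le\int|\nabla\phi|^2\qquad\forall\,\phi\in\lip_c(M),
\]
then $\int_M\hat A(M)\wedge(e^\omega-1)=0$.
\end{lemma}

\begin{proof}
Choose $C_1$ so that the twisting term in the Lichnerowicz formula has norm at most $C_1|\omega|$. Let $L$ be trivialized outside a compact subset of $B_a=B_a(o)$. By \eqref{hardy}, there is $\eps>0$ with $4\eps\int_{B_{a+1}}\phi^2\le\int|\nabla\phi|^2$. Thus $V=\frac14q+C_1|\omega|+\eps\mathbf 1_{B_{a+1}}$ satisfies
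\begin{equation}\label{V}
\int V\phi^2\le\frac34\int|\nabla\phi|^2\qquad\forall\,\phi\in\lip_c(M).
\end{equation}
Put $R=a+1+1/\eps$. Let $X$ be the spin double of a smooth compact domain containing $B_{R+3}$, with a smooth metric that agrees with $g$ on one copy of $B_{R+2}$. Extend $L$ trivially from that copy to $X$. With $r=\operatorname{dist}(o,\cdot)$, define on $B_R$
\[
h_0=\begin{cases}0&\text{if } r\le a,\\ \eps(r-a)&\text{if } a\le r\le a+1,\\ (R-r)^{-1}&\text{if } a+1\le r<R.\end{cases}
\]
For a large constant $H$, let $h=\min\{h_0,H\}$ on $B_R$ and $h=H$ elsewhere. Then $h$ is Lipschitz on $X$, and $h^2-|\nabla h|\ge-\eps\mathbf 1_{B_{a+1}}$.

Let $S$ be the spinor bundle of $X$, with Dirac operator $D_X$ and twisted Dirac operator $D_L$. The self-adjoint operator
\[
\mathcal D=\begin{pmatrix}D_L&h\\h&-D_X\end{pmatrix}\qquad\text{on }(S\otimes L)\oplus S
\]
is well defined, since $L$ is trivialized on $\operatorname{supp}h$. It maps sections of $(S^+\otimes L)\oplus S^-$ to sections of $(S^-\otimes L)\oplus S^+$. By the Atiyah--Singer theorem, the index of this restriction is $\int_M\hat A(M)\wedge(e^\omega-1)$. It therefore suffices to show that $\ker\mathcal D=0$.

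Let $\mathcal D\sigma=0$ and $w=|\sigma|$. The Lichnerowicz formula gives
\[
0\ge\int_X|\nabla w|^2-\int_{B_R}Vw^2+(H^2-C)\int_{X\setminus B_R}w^2,
\]
with $C$ independent of $H$. Apply \eqref{V} to $w$ times a cut-off equal to $1$ on $B_R$ and decaying linearly to zero on $B_{R+1}\setminus B_R$. This gives
\[
\int_{B_R}Vw^2\le\frac78\int_X|\nabla w|^2+6\int_{X\setminus B_R}w^2 .
\]
For $H^2>C+6$ we conclude that $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo_bernstein}]
By \cite{cg}, the universal covering of $N$ is $\R^k\times K$ with $K$ compact and simply connected, and $K$ inherits a parallel spinor. Passing to the universal covering of $M$, we may assume $M\to\R^k\times K$. Note that $q=|A|^2$.

If $K$ is a point, the result is the Euclidean theorem: complete two-sided stable minimal hypersurfaces of $\R^{n+1}$ are flat for $n\le6$ \cite{fcs,cl,clms,mazet,hlw}. Otherwise, by the classification of holonomy groups in \cite{wang}, either $K$ has dimension $6$ or $7$, or $K$ is a K3 surface. If $k=0$, no such $M$ exists by Theorem \ref{teo_index}. The case $k=2$ reduces to $k=3$ by considering $M\times\R$, which is again stable. It remains to treat $k=1$, and $k=3$ with $K$ a K3 surface.

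\smallskip
\noindent\textbf{Step 1: compactness.}
By the Euclidean theorem and the standard point-picking argument (see \cite[Section 2.2]{cls}), complete two-sided stable minimal hypersurfaces of $\R^k\times K$ have uniformly bounded $|A|$. They therefore have uniformly bounded geometry of all orders. Modulo translations, they form a compact class under pointed smooth convergence. By Lemma \ref{lem_tg}, a member with $q\equiv0$ is a covering of some $\Pi\times K$, hence equal to it.

Let $\{x_j\}\subset M$ be a $1$-separated set, let $\ell\ge2$, and let $W\ge0$ be bounded. Put $W_j=\int_{B_\ell(x_j)}W$. Then
\begin{equation}\label{average}
\sum_jW_j\int_{B_\ell(x_j)}\phi^2\le C\int\big(W\phi^2+|\nabla\phi|^2\big)\qquad\forall\,\phi\in\lip_c(M).
\end{equation}
To see this, multiply $\phi(y)^2\le2\phi(z)^2+2|\phi(y)-\phi(z)|^2$ by $W(z)$ and integrate over $y,z\in B_\ell(x_j)$. Then use the local Poincar\'e inequality and the bounded overlap of the balls.

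Take $W=q$ and $\{x_j\}$ maximal. If $\inf_jW_j>0$, then \eqref{average} and \eqref{stab} give $\lambda_1(M)>0$, contrary to Theorem \ref{teo_eigen}. So $\inf_jW_j=0$ for every $\ell$. Consequently, there are points $y_j$ such that $(M,y_j)$ converges to some $\Pi\times K$.

If $k=1$, this limit is compact. Then $M$ is compact, and $q\equiv0$ by \eqref{stab}. From now on $k=3$ and $K$ is a K3 surface. We assume $q\not\equiv0$ and seek a contradiction.

\smallskip
\noindent\textbf{Step 2: an unbounded region fibred by K3 surfaces.}
Call $x$ \emph{good} if $q\le\eps$ on $B_{1/\eps}(x)$. By Step 1 we can fix $\eps\in(0,\sup q)$ so small that the following holds in every member of our class. Each good point $x$ has a neighbourhood which is a normal graph, of $C^1$ norm at most $\frac1{10}$, over $\mathbb D_x\times K$. Here $\mathbb D_x\subset\R^3$ is a flat disc of radius $10$ centred at the projection of $x$.

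Let $z_j$ be a point of $\{q\ge\eps\}$ nearest to $y_j$. Then $\operatorname{dist}(y_j,z_j)\to\infty$. A pointed limit of $(M,z_j)$ has $q\not\equiv0$, and it contains a ray $\gamma$ with $q\le\eps$ on each $B_t(\gamma(t))$. Replacing $M$ by this limit, we may assume that the set of good points has an unbounded connected component $\mathcal G$. By Theorem \ref{teo_split}, $M$ is non-parabolic and has one end.

For $x\in\mathcal G$, let $K_x\subset M$ be the fibre over the centre of $\mathbb D_x$, oriented by its projection to $K$. If $y\in\mathcal G$ is close to $x$, then in the chart $\mathbb D_x\times K$ the fibre $K_y$ is the graph of a map $K\to\mathbb D_x$. So $K_y$ is homologous to $K_x$, and the class $[K_x]\in H_4(M)$ is constant on $\mathcal G$.

Pulling back a fixed bump form of integral one on the unit disc gives a closed $2$-form $\omega_x$, which for the appropriate orientation is Poincar\'e dual to $K_x$. These forms are uniformly bounded and all define the same class in $H^2_c(M)$. Each $\omega_x$ is supported in $B_\ell(x)$, where $\ell=1/\eps+2\operatorname{diam}K+4$.

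\smallskip
\noindent\textbf{Step 3: a Hardy weight of infinite mass along $\mathcal G$.}
Let $\Gamma$ be the Green potential of some $0\le\mu\in C_c^\infty(M)$ with $\int\mu=1$, and set
\[
W=q+|\nabla\log\Gamma|^2 .
\]
By the Cheng--Yau gradient estimate, $W$ is bounded. By \eqref{stab} and the Hardy inequality for the superharmonic function $\Gamma$, we have $\int W\phi^2\le5\int|\nabla\phi|^2$. Let $\{x_j\}$ be a maximal $1$-separated subset of $\mathcal G$. We claim that $\sum_jW_j=\infty$.

Each point of $\partial\mathcal G$ lies within distance $1/\eps$ of a point where $q\ge\eps$, and $\nabla q$ is bounded. If $\partial\mathcal G$ is unbounded, infinitely many $W_j$ therefore exceed a fixed positive constant.

If $\partial\mathcal G$ is bounded, then $M\setminus\mathcal G$ is bounded, because $M$ has one end. For small $t>0$, testing $-\Delta\Gamma=\mu$ with $\min\{\Gamma,t\}$ gives $\int_{\{\Gamma<t\}}|\nabla\Gamma|^2=t$. Hence $\int_MW\ge1/t$ for all small $t$, and so $\int_{\mathcal G}W=\infty$. This proves the claim.

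\smallskip
\noindent\textbf{Step 4: conclusion.}
For large $J$, put
\[
s_J=\sum_{j\le J}W_j,\qquad\omega=\frac1{s_J}\sum_{j\le J}W_j\,\omega_{x_j}.
\]
By \eqref{average},
\[
\int|\omega|\phi^2\le\frac C{s_J}\int|\nabla\phi|^2\qquad\forall\,\phi\in\lip_c(M),
\]
where $C$ is independent of $J$ and $s_J\to\infty$.

The form $\omega_{x_1}$ is the Chern form of a line bundle pulled back from the disc and trivialized outside a compact set. By Step 2, $\omega-\omega_{x_1}$ is the differential of a compactly supported $1$-form. After changing the connection on a compact set, the Chern form becomes $\omega$. For large $J$, Lemma \ref{lem_twist} thus gives $\int_M\hat A(M)\wedge(e^\omega-1)=0$.

This integral depends only on the class of $\omega$ in $H^2_c(M)$. Since $\omega_{x_1}\wedge\omega_{x_1}=0$ and $K_{x_1}$ has trivial normal bundle, it equals
\[
\int_{K_{x_1}}\hat A(M)=\hat A(K)=\pm2 .
\]
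This contradiction shows that $q\equiv0$.
\end{proof}

\end{document}
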